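\documentclass{article}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Pw}{\mathcal{P}}

\title{A short proof that New Foundations is consistent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof in ZFC of the theorem of Holmes and Wilshaw \cite{hw} that Quine's set theory New Foundations is consistent. Like them, we build a model of tangled type theory. Our types consist of finitely supported sets over a graph with tagged vertices, which is defined explicitly before any type is built. All the permutations we need come from one back-and-forth argument. The proof also shows that New Foundations is no stronger than simple type theory with Infinity.
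\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Introductory note}

Quine introduced New Foundations (NF) in 1937 \cite{nf}. Specker proved that it refutes Choice \cite{notac}, and Jensen proved that its variant with urelements is consistent \cite{nfu}. Holmes reduced the consistency of NF itself to that of tangled type theory (TTT) \cite{tangled}. Holmes and Wilshaw then constructed a model of TTT and verified the construction in Lean \cite{hw}. Their argument is long, and they express the hope for a simpler one. We give a simpler proof of their theorem.

\begin{theorem}\label{thm:main}
For every limit ordinal $\lambda$, the theory TTT with types indexed by $\lambda$ has a model. Consequently NF is consistent.
\end{theorem}

The difficulty in modelling TTT is that each type must serve as the power set of every lower type. Our type $\tau_\alpha$ will be the set of finitely supported subsets of a set $U_\alpha$ on which a group $G_\alpha$ acts. For $\beta<\alpha$ we arrange that each of $U_\alpha$ and $\tau_\beta$ is an equivariant image of part of the other. By Cantor--Schr\"oder--Bernstein, they then have isomorphic sets of finitely supported subsets.

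To map part of $U_\alpha$ onto $\tau_\beta$, we name each element of $\tau_\beta$ by a support and an ordinal. For the other direction, we place in $\tau_\beta$ the neighbourhoods of certain vertices of a generic graph, and tag those vertices with elements of $U_\alpha$. These tags are respected by $G_\alpha$ and ignored by $G_\beta$, so they might give rise to new subsets of the types below $\beta$. The genericity of the graph ensures that they do not, and this gives comprehension.

Apart from textbook facts, the only result quoted in the proof of Theorem \ref{thm:main} is Specker's theorem on typical ambiguity (Theorem \ref{thm:specker}). The proof has not been formalized.

\subsection{Debts to earlier work}

The overall plan is that of \cite{hw}. From there we take the indexing of atoms by descending sequences of types, allowable permutations and their derivatives, the coding of one type by sets of atoms lying in another, and a Schr\"oder--Bernstein argument for extensionality. Our labels play the part of their coding functions. Theorem \ref{thm:extension} replaces their Freedom of Action theorem, and Lemma \ref{lem:descent} follows the strategy of their verification of the axiom of union.

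The simplification comes from two changes. First, neighbourhoods in a graph replace their litters and near-litters. Finite supports then suffice, and there are no approximations, interference conditions or incomplete orbits to handle. Second, our tags are words of atoms, whereas their coding maps refer to model elements already constructed. The types can therefore be defined independently of one another. This removes their main recursion, its eleven hypotheses, and the position functions on the types. It also becomes unnecessary to compute the cardinalities of the types.

The graph is an uncountable relative of Rado's \cite{rado}, the back-and-forth method is the one familiar from Fra\"iss\'e's work \cite{fraisse}, and supports come from the Fraenkel--Mostowski method. Peng, Shen and Wu \cite{psw} have used a homogeneous structure carrying a function onto codes for symmetric sets, in order to map $[A]^2$ onto $\Pw(A)$ in a permutation model. Gabbay \cite{gabbay} has proposed a different argument for the consistency of NF, which also uses finite supports over $\beth_\omega$ atoms and a cardinality count. We know of no independent verification of that argument and do not rely on it.

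\section{The relevant theories}

\subsection{Simple type theory and New Foundations}

The theory TST has one sort, or \emph{type}, for each natural number. The formula $x=y$ is allowed when $x$ and $y$ have the same type, and $x\in y$ when the type of $y$ is one more than that of $x$. The axioms are the universal closures of all well-typed instances of
\[
\forall z\,(z\in x\leftrightarrow z\in y)\rightarrow x=y
\qquad\text{and}\qquad
\exists y\,\forall x\,(x\in y\leftrightarrow\phi),
\]
where $y$ is not free in $\phi$. These are \emph{extensionality} and \emph{comprehension}. NF is the one-sorted theory obtained by erasing the types from these axioms, distinct variables remaining distinct.

Let $\phi^+$ be the result of raising every type in $\phi$ by one. The \emph{Ambiguity Scheme} consists of the sentences $\phi\leftrightarrow\phi^+$, for $\phi$ a sentence of the language of TST.

\begin{theorem}[Specker \cite{ambiguity}]\label{thm:specker}
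If TST together with the Ambiguity Scheme is consistent, then NF is consistent.
\end{theorem}

\subsection{Tangled type theory}

Let $\lambda$ be a limit ordinal. The theory TTT has a type for each $\alpha<\lambda$, and a membership relation $\in_{\beta,\alpha}$ from type $\beta$ to type $\alpha$ whenever $\beta<\alpha$. Its axioms say that for every strictly increasing sequence $\alpha_0<\alpha_1<\cdots$ below $\lambda$, the types $\alpha_i$ with the relations $\in_{\alpha_i,\alpha_{i+1}}$ satisfy TST. The following reduction adapts Jensen's use of Ramsey's theorem.

\begin{theorem}[Holmes \cite{tangled}]\label{thm:holmes}
If TTT has a model, then NF is consistent.
\end{theorem}

\begin{proof}
Fix a model of TTT and a finite set $\Sigma$ of sentences of TST, all using only types below $n$. Colour each $n$-element subset of $\lambda$ by the set of $\phi\in\Sigma$ that are true when types $0,\dots,n-1$ are read as the members of that subset in increasing order. Ramsey's theorem gives an infinite homogeneous set $\alpha_0<\alpha_1<\cdots$. These types form a model of TST. It satisfies $\phi\leftrightarrow\phi^+$ for each $\phi\in\Sigma$, because $\{\alpha_0,\dots,\alpha_{n-1}\}$ and $\{\alpha_1,\dots,\alpha_n\}$ have the same colour. Now apply compactness and Theorem \ref{thm:specker}.
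\end{proof}

\section{Description of the model}\label{s:description}

We work in ZFC. Fix a limit ordinal $\lambda$ and put $\mu=\beth_\lambda$. The case $\lambda=\omega$ is enough for the consistency of NF. We index the types by the \emph{nonzero} ordinals below $\lambda$, which again have order type $\lambda$, and call these \emph{type indices}.

\subsection{Points, edges and tags}

\begin{definition}[addresses and points]
An \emph{address} is a nonempty, finite, strictly decreasing sequence of ordinals below $\lambda$ whose first term is not $0$. Juxtaposition denotes concatenation. If the address $A$ does not end in $0$, we call $A$ and $A0$ \emph{partners} of each other. Every address has exactly one partner.

A \emph{point} is a pair $x=(A,\xi)$, where $A$ is an address and $\xi<\mu$. We call $\xi$ the \emph{height} of $x$, and the words \emph{lower} and \emph{higher} refer to height. A \emph{root} is a point whose address has length one. For a type index $\alpha$, let $M_\alpha$ be the set of points whose address begins with $\alpha$.

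If $CA$ is an address, write $Cx=(CA,\xi)$. In particular, for type indices $\beta<\alpha$, the map $x\mapsto\alpha x$ copies $M_\beta$ onto the set $\alpha M_\beta$ of points whose address begins with $\alpha\beta$.
\end{definition}

\begin{definition}[words]
Let $B$ be an address with last term $\gamma\neq0$. Then $U_B$ is the set of all \emph{words}
\[
u=(\ell,x_1,\dots,x_k),\qquad 0\le k<\omega,
\]
where $\ell<\beth_\gamma$ and the $x_i$ are points whose addresses properly extend $B$. We call $\ell$ the \emph{label} of $u$, and say that $u$ \emph{mentions} the $x_i$. A map on points is applied to a word by applying it to each $x_i$ and leaving the label alone. Thus $U_{C\gamma}=\{Cu:u\in U_\gamma\}$. Note that no word mentions a root.
\end{definition}

\begin{lemma}[the tagged graph]\label{lem:graph}
There are a graph on the set of all points, and an assignment of a \emph{tag} $t(x)\in U_B$ to each non-root $x$, where $B$ is the address of $x$ with its last term removed, with the following properties.
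\begin{enumerate}
\item[(S1)] Neighbours have partner addresses and different heights. Each point has only finitely many lower neighbours, and the tag of a point mentions only lower points.

\item[(S2)] Let $A$ be an address and $F$ a finite set of points with the partner address. There are $\mu$ points with address $A$ whose set of lower neighbours is exactly $F$. If $A=B\beta$ with $B$ nonempty, and $u\in U_B$, then $\mu$ of these points have tag $u$.

\item[(S3)] Let $\beta<\alpha$ be type indices and $x,y\in M_\beta$. Then $\alpha x,\alpha y$ are neighbours iff $x,y$ are. If $x$ is not a root, then $t(\alpha x)=\alpha t(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $\mu$ pairs $(H,v)$ in which $H$ is a finite subset of $\mu$ and $v\in U_\gamma$ for some type index $\gamma$. List them as $(H_\xi,v_\xi)$ for $\xi<\mu$, with each pair occurring $\mu$ times.

For $\eta<\xi$, join $(A,\xi)$ to $(A',\eta)$ iff $A,A'$ are partners and $\eta\in H_\xi$. There are no other edges. A non-root has the form $x=(C\gamma\beta,\xi)$, with $C$ possibly empty. Put $t(x)=Cv_\xi$ if $v_\xi$ belongs to $U_\gamma$ and mentions only points of height below $\xi$. Otherwise let $t(x)$ be the word $(0)$.

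Properties (S1) and (S3) are immediate. For (S2), let $H$ be the set of heights of members of $F$. If $A=C\gamma\beta$, write $u=Cv$ with $v\in U_\gamma$; if $A$ has length one, take any $v$. There are $\mu$ ordinals $\xi$ with $(H_\xi,v_\xi)=(H,v)$ that exceed the finitely many heights occurring in $H$ and $v$. For each of them, $(A,\xi)$ is as required.
\end{proof}

We fix this graph and these tags, and use only (S1)--(S3) from now on. The last clause of (S3) says nothing about roots: a root $r$ of $M_\beta$ has no tag, but its copy $\alpha r$ has a tag in $U_\alpha$.

\subsection{Allowable permutations and supports}

\begin{definition}[closed sets]
A set of points is \emph{closed} if it contains every point mentioned by the tag of any of its members. The \emph{closure} of a set is its least closed superset.
\end{definition}

By (S1) and induction on height, the closure of a single point is finite. Hence every finite subset of $M_\alpha$ has a finite closure, which lies in $M_\alpha$. Taking the closure adds no roots.

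\begin{definition}[allowable maps]
An \emph{allowable map} of $M_\alpha$ is a bijection $p:D\to D'$ between closed subsets of $M_\alpha$ that preserves addresses, adjacency and non-adjacency, and satisfies $t(p(x))=p(t(x))$ for every non-root $x\in D$. It need not preserve heights. The allowable maps with $D=D'=M_\alpha$ form a group $G_\alpha$, which acts on $M_\alpha$ and on $U_\alpha$.
\end{definition}

\begin{definition}[derivatives]
Let $\beta<\alpha$ be type indices and $g\in G_\alpha$. Since $g$ preserves addresses, the equation
\[
g(\alpha x)=\alpha g_\beta(x)\qquad(x\in M_\beta)
\]
defines a permutation $g_\beta$ of $M_\beta$. By (S3), $g_\beta\in G_\beta$. The map $g\mapsto g_\beta$ is a homomorphism, and through it we regard any $G_\beta$-set as a $G_\alpha$-set.
\end{definition}

\begin{definition}[supports]
Let $X$ be a $G_\alpha$-set. A \emph{support} of $z\in X$ is a finite set $S\subseteq M_\alpha$ such that every $g\in G_\alpha$ fixing $S$ pointwise fixes $z$. The group acts on subsets of $X$ by taking images, and $\Pw_\alpha(X)$ denotes the set of those subsets of $X$ that have a support.
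\end{definition}

If $S$ supports $z$ then $g[S]$ supports $gz$, so $\Pw_\alpha(X)$ is again a $G_\alpha$-set. If $S\subseteq M_\beta$ supports an element of a $G_\beta$-set, then $\alpha S$ supports that element for the action of $G_\alpha$. Note that $\alpha S$ contains no roots.

\subsection{The types and their membership relations}

\begin{definition}[types]
For each type index $\alpha$, let $\tau_\alpha=\Pw_\alpha(U_\alpha)$.
\end{definition}

Membership is obtained from the following proposition, proved in Section \ref{ss:power}.

\begin{proposition}\label{prop:power}
For all type indices $\beta<\alpha$ there is a $G_\alpha$-equivariant bijection $e_{\beta,\alpha}:\tau_\alpha\to\Pw_\alpha(\tau_\beta)$.
\end{proposition}

\begin{definition}[membership]
Fix such bijections. For $x\in\tau_\beta$ and $y\in\tau_\alpha$, let $x\in_{\beta,\alpha}y$ mean $x\in e_{\beta,\alpha}(y)$.
\end{definition}

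\section{Verification that the structure is a model}\label{s:verification}

\subsection{The extension theorem}

\begin{theorem}[extension]\label{thm:extension}
Every finite allowable map of $M_\alpha$ extends to an element of $G_\alpha$.
\end{theorem}

\begin{proof}
Let $p_0:S\to S'$ be the given map. Fewer than $\mu$ addresses begin with $\alpha$, so we can well-order $M_\alpha$ in order type $\mu$ with lower points coming before higher ones.

Call an allowable extension $p:D\to D'$ of $p_0$ \emph{good} if every point of $D\setminus S$ has all its lower neighbours in $D$, and every point of $D'\setminus S'$ has all its lower neighbours in $D'$. The map $p_0$ is good, and so is the union of a nonempty chain of good maps.

Suppose that $p:D\to D'$ is good and $|D|<\mu$, and let $x$ be the first point of $M_\alpha\setminus D$. We show that $p$ has a good extension to $D\cup\{x\}$. All points of $M_\alpha$ lower than $x$ are in $D$, including the lower neighbours of $x$ and the points mentioned by its tag. Let $F$ be the set of all neighbours of $x$ in $D$. By goodness, a member of $F$ that is higher than $x$ lies in $S$. So $F$ is finite.

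By (S2) there are $\mu$ points $y$ with the same address as $x$, whose set of lower neighbours is $p[F]$, and with $t(y)=p(t(x))$ if $x$ is not a root. Choose one that is outside $D'$ and higher than every point of $S'$. A higher neighbour of $y$ in $D'$ would lie in $D'\setminus S'$, and goodness would then put $y$ in $D'$. So the neighbours of $y$ in $D'$ are exactly the members of $p[F]$. It follows that $p\cup\{(x,y)\}$ is allowable and good.

By symmetry, we can also add the first point of $M_\alpha\setminus D'$ to the range. Alternate these two steps for $\mu$ rounds, taking unions at limits. Before each round the map has size less than $\mu$, and after round $i$ the $i$th point of $M_\alpha$ is in both its domain and its range. The union of all these maps is in $G_\alpha$.
\end{proof}

\subsection{Counting orbits}

\begin{lemma}\label{lem:count}
The group $G_\beta$ has at most $\beth_\beta$ orbits on $M_\beta^{<\omega}\times U_\beta$.
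\end{lemma}

\begin{proof}
Given $(s,u)$, list the closure of the set of points occurring in $s$ or $u$ as $y_1,\dots,y_n$, without repetition. Record the address of each $y_i$ and which pairs $y_i,y_j$ are neighbours. Record also $s$, $u$ and the tags $t(y_i)$, with each point $y_j$ replaced by its index $j$.

This record is a finite object built from natural numbers, ordinals $\le\beta$ and labels below $\beth_\beta$. There are therefore at most $\beth_\beta$ records. If $(s',u')$ has the same record, with list $y'_1,\dots,y'_n$, then $y_i\mapsto y'_i$ is an allowable map taking $(s,u)$ to $(s',u')$. By Theorem \ref{thm:extension}, the two pairs lie in the same orbit.
\end{proof}

\subsection{Each type is a power set of every lower type}\label{ss:power}

For $G_\alpha$-sets $X$ and $Y$, write $X\le^*Y$ if there is an equivariant map from an invariant subset of $Y$ onto $X$.

\begin{lemma}\label{lem:csb}
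If $X\le^*Y$ and $Y\le^*X$, there is an equivariant bijection from $\Pw_\alpha(X)$ to $\Pw_\alpha(Y)$.
\end{lemma}

\begin{proof}
If $q$ witnesses $X\le^*Y$, then $Z\mapsto q^{-1}[Z]$ is an equivariant injection on the subsets of $X$, and a support of $Z$ also supports $q^{-1}[Z]$. So there are equivariant injections $f:\Pw_\alpha(X)\to\Pw_\alpha(Y)$ and, likewise, $h:\Pw_\alpha(Y)\to\Pw_\alpha(X)$. The set
\[
W=\bigcup_{n<\omega}(h\circ f)^n\big[\Pw_\alpha(X)\setminus\operatorname{ran}h\big]
\]
is invariant. Hence the usual Schr\"oder--Bernstein bijection, which is $f$ on $W$ and $h^{-1}$ elsewhere, is equivariant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:power}]
Since $\tau_\alpha=\Pw_\alpha(U_\alpha)$, it suffices by Lemma \ref{lem:csb} to show that $U_\alpha\le^*\tau_\beta$ and $\tau_\beta\le^*U_\alpha$.

\emph{Proof that $U_\alpha\le^*\tau_\beta$.} For a root $r$ of $M_\beta$, put
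\[
N(r)=\{(0,x):x\text{ is a neighbour of }r\}\subseteq U_\beta.
\]
For $g\in G_\beta$ we have $gN(r)=N(g(r))$. Thus $\{r\}$ supports $N(r)$, and the sets $N(r)$ form an invariant subset of $\tau_\beta$. If $r'$ is another root of $M_\beta$, then (S2) gives a point with address $\beta0$, higher than $r'$, whose only lower neighbour is $r$. So $N(r)\ne N(r')$, and the map
\[
N(r)\longmapsto t(\alpha r)
\]
is well defined. It is onto $U_\alpha$ by (S2), applied to the address $\alpha\beta$. It is equivariant because, for $g\in G_\alpha$,
\[
t(\alpha g_\beta(r))=t(g(\alpha r))=g(t(\alpha r)).
\]

\emph{Proof that $\tau_\beta\le^*U_\alpha$.} A $G_\beta$-invariant relation $R\subseteq M_\beta^{<\omega}\times U_\beta$ is a union of orbits. By Lemma \ref{lem:count} there are at most $2^{\beth_\beta}\le\beth_\alpha$ such relations. List them, with repetitions if necessary, as $R_\ell$ for $\ell<\beth_\alpha$.

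Put $R(s)=\{u:(s,u)\in R\}$. For invariant $R$ and $g\in G_\beta$ we have $gR(s)=R(gs)$. Thus $R(s)$ is supported by the entries of $s$ and belongs to $\tau_\beta$, and
\[
(\ell,\alpha x_1,\dots,\alpha x_k)\longmapsto R_\ell(\langle x_1,\dots,x_k\rangle)
\qquad(\ell<\beth_\alpha,\ x_i\in M_\beta)
\]
is a $G_\alpha$-equivariant map from an invariant subset of $U_\alpha$ to $\tau_\beta$. To see that it is onto, let $Z\in\tau_\beta$ and let $s$ list a support of $Z$. The relation $R=\{(gs,gu):g\in G_\beta,\ u\in Z\}$ is invariant, and
\[
R(s)=\{gu: g\in G_\beta,\ gs=s,\ u\in Z\}=Z.\qedhere
\]
\end{proof}

\subsection{Impredicativity: higher groups add no subsets}

\begin{lemma}[descent]\label{lem:descent}
Let $\beta<\alpha$ be type indices, and let $X$ be a $G_\beta$-set in which every element has a support containing no roots. Then $\Pw_\alpha(X)\subseteq\Pw_\beta(X)$.
\end{lemma}

\begin{proof}
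Let $Z\in\Pw_\alpha(X)$, with closed support $S\subseteq M_\alpha$. We show that
\[
S_0=\{x\in M_\beta:\alpha x\in S\}
\]
supports $Z$ for the action of $G_\beta$. Let $g\in G_\beta$ fix $S_0$ pointwise, and let $z\in X$. We must show that $z\in Z$ iff $gz\in Z$. Choose a closed support $T\subseteq M_\beta$ of $z$ containing no roots.

Let $\hat g$ be the permutation of $M_\alpha$ that sends $\alpha x$ to $\alpha g(x)$ for $x\in M_\beta$ and fixes all other points. It preserves addresses and fixes $S$ pointwise. The partner of an address beginning with $\alpha\beta$ also begins with $\alpha\beta$, since $\beta\neq0$. So no edge leaves $\alpha M_\beta$, and by (S3) the map $\hat g$ preserves adjacency and non-adjacency.

It also respects the tags of the points of $S\cup\alpha T$. For $S$ this holds because $S$ is closed and fixed pointwise. Since $T$ contains no roots, (S3) shows that $\alpha T$ and $\alpha g[T]$ are closed, and that for $x\in T$,
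\[
t(\hat g(\alpha x))=\alpha\, t(g(x))=\alpha\, g(t(x))=\hat g(t(\alpha x)).
\]
Thus the restriction of $\hat g$ to $S\cup\alpha T$ is a finite allowable map. Extend it to $h\in G_\alpha$ by Theorem \ref{thm:extension}. As $h$ fixes $S$ pointwise, $h_\beta Z=Z$. As $h_\beta$ agrees with $g$ on $T$, we have $h_\beta z=gz$. Hence $z\in Z$ iff $gz\in Z$.
\end{proof}

\subsection{The structure is a model of TTT}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix type indices $\alpha_0<\alpha_1<\cdots$. We check the axioms of TST for the types $\tau_{\alpha_i}$. Extensionality holds because the maps $e_{\beta,\alpha}$ are injective.

For comprehension, let $Z\subseteq\tau_{\alpha_i}$ be defined by a formula with parameters. Choose $n>i$ so that the formula involves only types among $\alpha_0,\dots,\alpha_n$. For $j\le k\le n$, let $G_{\alpha_k}$ act on $\tau_{\alpha_j}$ through the successive derivative maps
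\[
G_{\alpha_k}\to G_{\alpha_{k-1}}\to\cdots\to G_{\alpha_j}.
\]
Prefixing $\alpha_k\cdots\alpha_{j+1}$ to a support of an element of $\tau_{\alpha_j}$ gives a support for this action, and if $j<k$ this support contains no roots.

Each $e_{\alpha_j,\alpha_{j+1}}$ is equivariant, so $G_{\alpha_n}$ acts by automorphisms on the structure formed by $\tau_{\alpha_0},\dots,\tau_{\alpha_n}$ and the membership relations between consecutive types. An automorphism that fixes the parameters fixes $Z$. Hence the union of supports of the parameters supports $Z$, and $Z\in\Pw_{\alpha_n}(\tau_{\alpha_i})$.

For each $k$ with $i<k<n$, Lemma \ref{lem:descent} applies to the $G_{\alpha_k}$-set $\tau_{\alpha_i}$. Therefore
\[
Z\in\Pw_{\alpha_n}(\tau_{\alpha_i})\subseteq\Pw_{\alpha_{n-1}}(\tau_{\alpha_i})\subseteq\cdots\subseteq\Pw_{\alpha_{i+1}}(\tau_{\alpha_i}).
\]
So $Z=e_{\alpha_i,\alpha_{i+1}}(y)$ for some $y\in\tau_{\alpha_{i+1}}$, and $y$ witnesses comprehension.

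We have a model of TTT, and NF is consistent by Theorem \ref{thm:holmes}.
\end{proof}

\section{Conclusions and extended results}

The proof is now complete. We record two consequences of the method.

\subsection{Models containing all small subsets}

The models of \cite{hw} contain all subsets of a type that are smaller than a prescribed cardinal. Ours can be given the same property by changing the parameters.

\begin{proposition}
Let $\kappa$ be an infinite regular cardinal and $\lambda$ a limit ordinal. There is a model of TTT with types indexed by $\lambda$ in which, for $\beta<\alpha$, every set of fewer than $\kappa$ objects of type $\beta$ is the extension of an object of type $\alpha$.
\end{proposition}

\begin{proof}
Put $\nu_\gamma=\beth_{\kappa+\gamma+1}$ and $\mu=\nu_\lambda$. Use $\nu_\gamma$ in place of $\beth_\gamma$ as the bound on labels. Addresses remain finite. Replace ``finite'' by ``of size less than $\kappa$'' for words, sets of lower neighbours, supports, the sequences $s$, and the maps in Theorem \ref{thm:extension}.

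Sections \ref{s:description} and \ref{s:verification} then go through, for the following reasons. Closures of small sets are small because $\kappa$ is regular. Small sets of heights are bounded because $\operatorname{cf}\mu>\kappa$. There are $\mu$ pairs in Lemma \ref{lem:graph} because $\mu^\kappa=\mu$, and at most $\nu_\beta$ records in Lemma \ref{lem:count} because $\nu_\beta^\kappa=\nu_\beta$. Finally, $2^{\nu_\beta}\le\nu_\alpha$ for $\beta<\alpha$.

A union of fewer than $\kappa$ supports now has size less than $\kappa$, so every subset of $\tau_\beta$ of size less than $\kappa$ belongs to $\Pw_\alpha(\tau_\beta)$.
\end{proof}

\subsection{Consistency strength}

The construction in \cite{hw} needs $\beth_{\omega_1}$, and its authors leave open whether NF is any stronger than TST with Infinity. In our construction, finitely many types need only finitely many power sets.

Let MAC be Mac Lane set theory, whose axioms are Extensionality, Null Set, Pairing, Union, Infinity, Power Set, Foundation, Choice, Transitive Containment, and Separation for bounded formulas. It is equiconsistent with TST with Infinity; see \cite{mathias}.

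\begin{proposition}\label{prop:mac}
For each finite set $\Gamma$ of axioms of TST and instances of the Ambiguity Scheme, MAC proves that $\Gamma$ has a model.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of $\phi$ for which $\phi\leftrightarrow\phi^+$ is one of the instances in $\Gamma$. Choose $n\ge1$ so that $\Gamma$ uses only types $\le n$. By the finite Ramsey theorem, choose $N$ so that every colouring of the $n$-element subsets of $\{1,\dots,N\}$ with $2^{|\Sigma|}$ colours has a homogeneous set of size $n+1$.

Carry out Sections \ref{s:description} and \ref{s:verification} for the type indices $1,\dots,N$ only. There are then finitely many addresses, and $\mu=\beth_N$ suffices. For this fixed $N$, MAC proves that $\Pw^N(\omega)$ exists and has a well-ordering of least order type. Use that well-ordering in place of $\mu$, and its initial segments in place of the smaller ordinals.

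The points, words, groups, types and bijections are all obtained by bounded separation from sets built from $\Pw^N(\omega)$ by finitely many products and power sets. The only transfinite recursion, in Theorem \ref{thm:extension}, runs along a well-ordered set and takes its values in the set $\Pw(M_\alpha\times M_\alpha)$, which is given in advance. The cardinal arithmetic needed is $|X^{<\omega}|=|X|$ for infinite $X$. All of this is available in MAC.

So MAC proves that any $n+1$ of these types, taken in increasing order, satisfy the axioms of TST in $\Gamma$. A homogeneous set for the colouring in the proof of Theorem \ref{thm:holmes} gives a model of all of $\Gamma$.
\end{proof}

Thus a contradiction in TST with the Ambiguity Scheme would yield one in MAC. By Theorem \ref{thm:specker}, NF is consistent relative to MAC, and hence relative to TST with Infinity. Conversely, NF proves Infinity \cite{notac} and so interprets TST with Infinity. The two theories therefore have the same consistency strength.

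\end{document}
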